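\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\FF}{\mathbb F}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Iqm}{\mathfrak m^{[q^m]}}
\newcommand{\tQ}{\widetilde Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\qbin}[3]{\genfrac{[}{]}{0pt}{}{#1}{#2}_{#3}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\init}{in}
\DeclareMathOperator{\orb}{orb}

\title{Parabolic invariants of polynomials mod Frobenius powers}
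\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjectures of Lewis, Reiner, and Stanton on the invariants
of $\GL_n(\Fq)$ and its parabolic subgroups in a polynomial ring modulo a
Frobenius power of the irrelevant ideal, for all $n$, all $q$, and all
Frobenius powers. They are cases of one formula, which also covers the
pointwise stabilizer of any subspace and thus extends a theorem of
Drescher and Shepler for hyperplanes. The proof deforms the quotient ring
over a Dickson algebra. It establishes the basis and the filtration
conjectured by Ha, Hai, and Nghia, and it determines the cofixed spaces
of the polynomial ring. We also find the Hilbert series for every group
fixing a hyperplane over an arbitrary finite field.
\end{abstract}

\maketitle

\section{Introduction}

Lewis, Reiner, and Stanton~\cite{LRS} proposed in 2017 a formula for the
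Hilbert series of the invariants of $\GL_n(\Fq)$, and of each of its
parabolic subgroups, in the ring
\[
Q=Q_m(n)=S/\Iqm,\qquad\text{where}\quad S=\Fq[x_1,\ldots,x_n],\quad
\Iqm=(x_1^{q^m},\ldots,x_n^{q^m}).
\]
Here $q$ is a power of a prime $p$, and $x_1,\ldots,x_n$ are coordinates
on $V=\Fq^n$. Drescher and Shepler~\cite{DS} proved a local analog, for
the pointwise stabilizer of a hyperplane. We show that the local case
controls the global one, and we prove a formula containing both.

Let $\alpha=(\alpha_1,\ldots,\alpha_\ell)$ be a composition of an integer
$a\le n$, with partial sums $A_i=\alpha_1+\cdots+\alpha_i$, and set
$r=n-a$. Let $G_{\alpha,r}\subset\GL_n(\Fq)$ be the group of linear
substitutions that preserve each space $\Span(x_1,\ldots,x_{A_i})$ and
send each $x_j$ with $j>a$ into $x_j+\Span(x_1,\ldots,x_a)$. Thus
$G_{\alpha,0}$ is the parabolic subgroup $P_\alpha$, and $G_{(a),n-a}$ is
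the pointwise stabilizer of a subspace of $V$ of codimension $a$.

For integers $\beta=(\beta_1,\ldots,\beta_\ell)$, write $\beta\le\alpha$
if $0\le\beta_i\le\alpha_i$ for all $i$, and set
$B_i=\beta_1+\cdots+\beta_i$ and $|\beta|=B_\ell$, with $A_0=B_0=0$. The
$(q,t)$-multinomial coefficient of~\cite{RS} is
\[
\qbin{m}{\beta,\,m-|\beta|}{q,t}
=\frac{\prod_{j=0}^{|\beta|-1}(1-t^{q^m-q^j})}
{\prod_{i=1}^{\ell}\prod_{j=0}^{\beta_i-1}(1-t^{q^{B_i}-q^{B_{i-1}+j}})}\, .
\]
For $\beta=(k)$ it is the $(q,t)$-binomial coefficient
$\qbin{m}{k}{q,t}$. Put
$\kappa(\beta)=\sum_{i}(\alpha_i-\beta_i)(q^m-q^{B_i})$.

\begin{theorem}\label{main}
For all $q$, $\alpha$, and $r$, and all $m\ge0$,
\[
\Hilb\big(Q^{G_{\alpha,r}},t\big)
=\sum_{\beta\le\alpha,\ |\beta|\le m}
t^{\kappa(\beta)}\qbin{m}{\beta,\,m-|\beta|}{q,t}
\bigg(\frac{1-t^{q^m}}{1-t^{q^{|\beta|}}}\bigg)^{r}.
\]
\end{theorem}

The case $r=0$ is the parabolic conjecture of~\cite{LRS}. We give an
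explicit basis in Theorem~\ref{basis}. Taking $\ell=1$ yields the
following.

\begin{cor}\label{subspace}
If $G$ is the pointwise stabilizer in $\GL_n(\Fq)$ of a subspace of
codimension $a$, then
\[
\Hilb\big(Q^G,t\big)=\sum_{k=0}^{\min(a,m)}
t^{(a-k)(q^m-q^k)}\qbin{m}{k}{q,t}
\bigg(\frac{1-t^{q^m}}{1-t^{q^k}}\bigg)^{n-a}.
\]
\end{cor}

For $a=1$ this is~\cite[Theorem~1.1]{DS}. For $a=n$ it is the conjecture
for $\GL_n(\Fq)$ itself, \cite[Conjecture~1.2]{LRS}.

We also complete the local case. Arbitrary groups fixing a hyperplane
are treated in~\cite[Theorem~8.1]{DS} when $q$ is prime, and we remove
that restriction. Write $\lceil u\rceil_p$ for the least of
$1,p,p^2,\ldots$ that is at least $u$.

\begin{theorem}\label{hyperplane}
Suppose $G\subset\GL_n(\Fq)$ fixes a hyperplane pointwise. Let $K$ be its
subgroup of transvections, let $e=[G:K]$, and let
$1,\nu_1,\ldots,\nu_{n-1}$ be the degrees of the basic invariants of $K$.
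For $m\ge1$,
\[
\Hilb\big(Q^G,t\big)=\sum_{0\le j<q^m,\ e\mid j}t^j\
\prod_{i=1}^{n-1}\frac{1-t^{q^m}}{1-t^{\min(\nu_i,\,\lceil q^m-j\rceil_p)}}\, .
\]
\end{theorem}

\begin{example}
For $G=\GL_4(\FF_2)$ and $m=3$, the Hilbert series of $Q^G$ is
\[
1+t^8(1+t^2+t^3+t^4+t^5+t^6+t^8)+t^{18}(1+t+\cdots+t^6)+t^{28}.
\]
At $t=1$, the four terms count the subspaces of $\FF_2^3$ of dimensions
$3,2,1,0$.
\end{example}

\subsection*{Outline}
Section~\ref{sec:motivation} reviews earlier work. We prove
Theorem~\ref{hyperplane} in Section~\ref{sec:hyperplane}. In
Section~\ref{sec:deform}, we deform $Q$ over a Dickson algebra and use the
hyperplane case to show that every $G_{\alpha,r}$-invariant survives the
deformation. Section~\ref{sec:dickson} gives bases for the rings that
produce the $(q,t)$-multinomials. We construct invariants in
Section~\ref{sec:construct} and prove Theorem~\ref{main} in
Section~\ref{sec:hilbert}. Section~\ref{sec:modules} treats module
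structures and cofixed spaces. In Section~\ref{sec:orbits}, we show that
the dimension of $Q^G$ need not count orbits for a general reflection
group $G$.

\section{Motivation and earlier work}\label{sec:motivation}

\subsection*{The conjectures}
For a Coxeter group, the invariants in the graded parking space have a
$q$-Catalan number as their Hilbert series. The ring $Q$ was introduced
in~\cite{LRS} as a counterpart of the parking space for $\GL_n(\Fq)$. The
conjectured series for $Q^{P_\alpha}$ implies one for the cofixed space
$S_{P_\alpha}=S/\Span\{gf-f: g\in P_\alpha,\ f\in S\}$.

\subsection*{Known cases}
Lewis, Reiner, and Stanton verified their conjectures for $n\le2$ and for
$m\le1$, and Goyal~\cite{Goyal} constructed families of invariants. Ha,
Hai, and Nghia proved the parabolic conjecture for the Borel
subgroup~\cite{HHN1} and for all parabolic subgroups when
$n\le3$~\cite{HHN2}. They also conjectured an explicit basis and
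properties of a filtration, and they proved both for $n\le3$.
Phuc~\cite{Phuc} treats $\GL_4(\Fq)$ under an additional hypothesis, and
Hoang~\cite{Hoang} adapts the Borel argument to the unipotent group over
a prime field.

\subsection*{Sources of the argument}
The lower bound for $\dim Q^G$ by a number of orbits comes from
\cite[Section~6]{LRS} and \cite[Section~3]{HHN2}, where $x_i^{q^m}$ is
replaced by $x_i^{q^m}-x_i$. We replace it instead by the value at $x_i$
of the generic monic $q$-polynomial of degree $q^m$, which preserves the
grading. Our induction step is the case of a full hyperplane stabilizer,
due to Drescher and Shepler; we reprove it in the form we need. The
invariants in Section~\ref{sec:construct} are deformations of those built
with the delta operators of~\cite{HHN1,HHN2}, and the Dickson monomials
in Section~\ref{sec:dickson} are those of~\cite[Section~5]{RS}. Apart from
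standard facts, the proof of Theorem~\ref{main} quotes only the classical
description of the parabolic invariants of a polynomial ring.

\section{Groups fixing a hyperplane}\label{sec:hyperplane}

In this section, $G$ fixes a hyperplane pointwise, $m\ge1$, and $N=q^m$.
We name the variables $z,x_1,\ldots,x_{n-1}$, with $z$ defining the
hyperplane. Each $g\in G$ acts by $z\mapsto\chi(g)z$ and
$x_i\mapsto x_i+v_iz$ for some $v\in\Fq^{n-1}$. Then $K=\ker\chi$, the
index $e$ divides $q-1$, and $g\mapsto v$ identifies $K$ with an additive
subgroup of $\Fq^{n-1}$.

\subsection*{Basic invariants}
It is known that $S^K$ is a polynomial ring (see~\cite{HS}). We need the
following form of this fact.

\begin{lemma}\label{box}
After a linear change of $x_1,\ldots,x_{n-1}$, there are powers
$\nu_i\le q$ of $p$ and $K$-invariant forms $f_i\equiv x_i^{\nu_i}\pmod z$
with $S^K=\Fq[z,f_1,\ldots,f_{n-1}]$. Moreover, the monomials $v^b$ with
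$0\le b_i<\nu_i$ form a basis of the space of functions $K\to\Fq$.
\end{lemma}

\begin{proof}
Let $\mathcal A_j$ be the space of functions on $K$ spanned by the powers
$l^{p^i}$ of linear forms $l$ on $\Fq^{n-1}$ with $i<j$. Let $L_j$ be the
space of linear forms $l$ with $l^{p^j}|_K\in\mathcal A_j$. The $L_j$
increase with $j$, and $L_j$ contains every linear form once $p^j=q$.
Choose $x_1,\ldots,x_{n-1}$ adapted to this chain, and set $\nu_i=p^j$ for
the least $j$ with $x_i\in L_j$.

The map $l\mapsto l^{p^j}$ is a semilinear surjection onto
$\mathcal A_{j+1}/\mathcal A_j$ with kernel $L_j$, so this quotient has
dimension $\#\{i:\nu_i>p^j\}$. The union of the $\mathcal A_j$ is the
space of all additive maps $K\to\Fq$, which has dimension $\log_p|K|$.
Hence $\prod_i\nu_i=|K|$.

By construction, some additive polynomial
$\phi_i=x_i^{\nu_i}+(\text{terms of lower degree})$ vanishes on $K$. These
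relations show that the $|K|$ monomials $v^b$ span the functions on $K$,
so they are a basis. The forms $f_i=z^{\nu_i}\phi_i(x/z)$ are
$K$-invariant. Together with $z$, they are a system of parameters whose
degrees have product $|K|$, so they generate $S^K$.
\end{proof}

\subsection*{Initial forms}
For a subspace $M\subset Q$, let $\init_jM$ be the image of $M\cap z^jQ$
in $z^jQ/z^{j+1}Q$. For $0\le j<N$, we identify the latter with
$\Fq[x_1,\ldots,x_{n-1}]/(x_1^N,\ldots,x_{n-1}^N)$.

\begin{prop}\label{initial}
Let $0\le j<N$. If $e\nmid j$, then $\init_jQ^G=0$. If $e\mid j$, then
$\init_jQ^G$ is spanned by the monomials $x^u$ such that
$\min(\nu_i,\lceil N-j\rceil_p)$ divides $u_i$ for every $i$.
\end{prop}

\begin{proof}
The products $z^jx^bf^c$ with $0\le j<N$, $0\le b_i<\nu_i$, and
$0\le c_i<N/\nu_i$ form a basis of $Q$, since their initial forms
$z^j\prod_ix_i^{b_i+\nu_ic_i}$ run once through the monomials of $Q$. An
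element $v\in K$ acts as $\sum_{b'}v^{b'}\partial_{b'}$, summed over
$0\le b'_i<\nu_i$, where $\partial_0$ is the identity and
\[
\partial_{b'}(z^jx^bf^c)=\prod_i\binom{b_i}{b'_i}\cdot
z^{j+|b'|}x^{b-b'}f^c .
\]
The functions $v^{b'}$ are independent by Lemma~\ref{box}, so $Q^K$ is the
common kernel of the $\partial_{b'}$ with $b'\ne0$. Each $\partial_{b'}$
sends the basis elements that it does not kill to multiples of distinct
basis elements. Thus $Q^K$ is spanned by the basis elements it contains.

For $b\neq0$, Lucas' Theorem shows that the least $|b'|>0$ with
$\prod_i\binom{b_i}{b_i'}\ne0$ in $\Fq$ is the largest power of $p$
dividing all $b_i$. So $z^jx^bf^c$ lies in $Q^K$ exactly when
$\lceil N-j\rceil_p$ divides all $b_i$. This gives the claim for $K$.
Finally, $G/K$ has order $e$ prime to $p$ and acts on $\init_jQ^K$ by the
scalar $\chi^j$. Taking $G/K$-invariants is exact, and the claim for $G$
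follows.
\end{proof}

Summing $t^j\Hilb(\init_jQ^G,t)$ over $j$ proves Theorem~\ref{hyperplane}.

\begin{example}\label{fullstab}
The full pointwise stabilizer $L$ has $e=q-1$ and all $\nu_i=q$. So
$\init_{N-1}Q^L=Q_m(n-1)$. For each of the $(N-1)/(q-1)$ values
$j=0,q-1,\ldots,N-q$, the space $\init_jQ^L$ is the subalgebra generated
by the $x_i^q$, which is isomorphic to $Q_{m-1}(n-1)$ as an ungraded
$\GL_{n-1}(\Fq)$-module. All other $\init_jQ^L$ vanish. This recovers
\cite[Theorem~1.1]{DS}.
\end{example}

\section{Deforming the Frobenius irrelevant ideal}\label{sec:deform}

A \emph{$q$-polynomial} is a polynomial of the form $\sum_ic_iX^{q^i}$; it
is $\Fq$-linear in $X$. For a finite-dimensional $\Fq$-subspace $U$ of a
polynomial ring over $\Fq$, the product $F_U(X)=\prod_{u\in U}(X+u)$ is a
$q$-polynomial. When $U$ has basis $u_1,\ldots,u_s$, we write
\[
F_U(X)=X^{q^s}+d_{s,1}X^{q^{s-1}}+\cdots+d_{s,s}X .
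\]
The $d_{s,i}=d_{s,i}(u_1,\ldots,u_s)$ are the Dickson invariants. For
indeterminates $u_i$, they freely generate
$\Fq[u_1,\ldots,u_s]^{\GL_s(\Fq)}$~\cite{Dickson}.

Take new variables $w_1,\ldots,w_m$ of degree $1$ and set
\[
W=\Span(w_1,\ldots,w_m),\qquad T=\Fq[w_1,\ldots,w_m],\qquad
D=T^{\GL(W)},\qquad F=F_W .
\]
Let $D_+$ be the ideal of $D$ generated by the elements of positive
degree.

\begin{definition}
Let $\tQ=D[x_1,\ldots,x_n]/\big(F(x_1),\ldots,F(x_n)\big)$.
\end{definition}

The group $\GL_n(\Fq)$ acts $D$-linearly on $\tQ$, since $F$ is
$\Fq$-linear, and $\tQ/D_+\tQ=Q$. Call a polynomial \emph{reduced} if its
degree in each $x_j$ is less than $q^m$. The reduced monomials form a
homogeneous $D$-basis of $\tQ$.

A reduced polynomial over $T$ that vanishes on $W^n$ is zero. We may
therefore regard elements of $\tQ$ as functions $W^n\to T$, and extending
scalars to the fraction field of $T$ gives all functions from $W^n$ to
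that field. Hence, for any $G\subset\GL_n(\Fq)$, the rank of $\tQ^G$ over
$D$ is the number $\orb_m(G)$ of $G$-orbits on
$W^n\cong(\FF_{q^m})^n$.

\begin{lemma}\label{lift}
Let $G\subset\GL_n(\Fq)$. Then $\dim Q^G\ge\orb_m(G)$. If equality holds,
then
\begin{enumerate}
\item $\tQ^G$ is a free $D$-module, and reduction induces an isomorphism
$\tQ^G/D_+\tQ^G\cong Q^G$;
\item equality also holds for every group $G'\supset G$ with $[G':G]$
prime to $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\partial:\tQ\to\bigoplus_{g\in G}\tQ$, $h\mapsto(gh-h)_g$, is a
degree-preserving map of graded free $D$-modules. By homogeneous row and
column operations, it is the direct sum of an isomorphism and a map
$\partial':M\to M'$ of graded free modules with all entries in $D_+$. Then
$\tQ^G=\ker\partial'$, whereas $Q^G=M/D_+M$. This gives the inequality.
Equality forces $\partial'=0$, which proves (1).

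The relative transfer $[G':G]^{-1}\sum_{g\in G'/G}g$ is a $D$-linear
idempotent on $\tQ^G$ with image $\tQ^{G'}$. By (1), its reduction is the
relative transfer on $Q^G$, whose image is $Q^{G'}$. An idempotent on a
graded free module has the same rank as its reduction, and (2) follows.
\end{proof}

For $v\in W^n$, set $U_i(v)=\Span(v_1,\ldots,v_{A_i})\subset W$. Gaussian
elimination shows that $v$ and $v'$ lie in the same $G_{\alpha,r}$-orbit
exactly when
\begin{equation}\label{orbits}
U_i(v)=U_i(v')\ \text{ for all } i
\qquad\text{and}\qquad
v_j-v_j'\in U_\ell(v)\ \text{ for all } j>a .
\end{equation}

\begin{prop}\label{count}
For $G=G_{\alpha,r}$, we have $\dim Q^G=\orb_m(G)$.
\end{prop}

\begin{proof}
The index of $G_{(1^a),r}$ in $G_{\alpha,r}$ is a product of numbers of
complete flags, so it is prime to $p$. By Lemma~\ref{lift}(2), we may
assume $\alpha=(1^a)$. We induct on $a$, for all $m$ at once. The claim is
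clear if $m=0$, and also if $a=0$, when the group is trivial.

Otherwise, $G$ contains the pointwise stabilizer $L$ of $\ker x_1$ and the
group $G'=G_{(1^{a-1}),r}$ acting on $x_2,\ldots,x_n$. Taking initial
forms with respect to $z=x_1$ gives
$\init_jQ^G\subset(\init_jQ^L)^{G'}$. By Example~\ref{fullstab} and
induction,
\[
\dim Q^G\ \le\ \orb_m(G')+\frac{q^m-1}{q-1}\,\orb_{m-1}(G') .
\]
The right side equals $\orb_m(G)$. Indeed, the first term counts the
orbits with $v_1=0$. An orbit with $v_1\neq0$ is given by the line
$\Fq v_1$ and a $G'$-orbit on $(W/\Fq v_1)^{n-1}$. Lemma~\ref{lift}
supplies the reverse inequality.
\end{proof}

It remains to find a homogeneous $D$-basis of $\tQ^{G_{\alpha,r}}$.

\section{Dickson monomials}\label{sec:dickson}

Fix $\beta$ with $|\beta|\le m$. Let $U_i=\Span(w_1,\ldots,w_{B_i})$ for
$0\le i\le\ell$, and let $U_{\ell+1}=W$. Write $T_\beta\subset T$ for the
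ring of invariants of the stabilizer of this flag in $\GL(W)$. We have
$F_{U_i}=E_i\circ F_{U_{i-1}}$, where $E_i$ is the monic $q$-polynomial
whose roots form the space $F_{U_{i-1}}(U_i)$. Thus
$F=E_{\ell+1}\circ\cdots\circ E_1$.

By a theorem of Kuhn and Mitchell~\cite{KM} (see also~\cite{Hewett}),
$T_\beta$ is the polynomial ring on the nonleading coefficients of the
$q$-polynomials $E_1,\ldots,E_{\ell+1}$. Their degrees give
\begin{equation}\label{multinomial}
\Hilb(T_\beta,t)/\Hilb(D,t)=\qbin{m}{\beta,\,m-|\beta|}{q,t}.
\end{equation}

\begin{definition}\label{Delta}
For $0\le s\le m$, define $\Delta(m,s)\subset\mathbb Z_{\ge0}^s$ as
follows. If $s=0$ or $s=m$, it consists of the zero vector. Otherwise it
consists of the vectors
\begin{align*}
&(u,0)&&\text{for } u\in\Delta(m-1,s-1),\ \text{ and}\\
&qu+c+(0,\ldots,0,1)&&\text{for } u\in\Delta(m-1,s),\
c\in\{0,\ldots,q-1\}^s .
\end{align*}
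Let $\cM_\beta$ be the set of tuples $(f_1,\ldots,f_\ell)$ in which
$f_i=d_{B_i,1}^{u_1}\cdots d_{B_i,\beta_i}^{u_{\beta_i}}$ for some
$u\in\Delta(m-B_{i-1},\beta_i)$. Each $f_i$ is a
$\GL_{B_i}(\Fq)$-invariant polynomial in $B_i$ variables.
\end{definition}

By the $q$-Pascal rule, $|\Delta(m,s)|$ is the number of $s$-dimensional
subspaces of $\Fq^m$.

\begin{lemma}\label{span}
Let $E=X^{q^s}+d_1X^{q^{s-1}}+\cdots+d_sX$ and $E'$ be monic
$q$-polynomials over a commutative $\Fq$-algebra, with
$E'\circ E=X^{q^m}$. Then the monomials $d^u$ with $u\in\Delta(m,s)$ span
$R=\Fq[d_1,\ldots,d_s]$.
\end{lemma}

\begin{proof}
Comparing coefficients from the top shows that $E'$ has coefficients in
$R$. We induct on $m$. If $s=0$ or $s=m$, then $R$ is spanned by $1$.
Suppose $0<s<m$, and let $\epsilon$ be the coefficient of $X$ in $E'$, so
that $\epsilon d_s=0$.

Over $R/(d_s)$, we have $E=E_0\circ X^q$ with $E'\circ E_0=X^{q^{m-1}}$.
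So the monomials of the first kind in Definition~\ref{Delta} span
$R/(d_s)$.

Over $R/(\epsilon)$, we have $E'=E_0'\circ X^q$. Also
$X^q\circ E=E^{(q)}\circ X^q$, where $E^{(q)}$ has coefficients $d_i^q$.
Hence $E_0'\circ E^{(q)}=X^{q^{m-1}}$. By induction, the $d^{qu}$ with
$u\in\Delta(m-1,s)$ span the subalgebra of $R/(\epsilon)$ generated by the
$d_i^q$. So the $d^{qu+c}$ span $R/(\epsilon)$. As $\epsilon d_s=0$, the
monomials of the second kind span $d_sR$.
\end{proof}

\begin{prop}\label{flagbasis}
The products $\prod_if_i(w_1,\ldots,w_{B_i})$ with
$(f_1,\ldots,f_\ell)\in\cM_\beta$ form a $D$-basis of $T_\beta$. In
particular, \eqref{multinomial} is the generating function for their
degrees.
\end{prop}

\begin{proof}
Let $R_i$ be the quotient of $T_\beta/D_+T_\beta$ by the nonleading
coefficients of $E_1,\ldots,E_{i-1}$. Over $R_i$,
\[
F_{U_i}=E_i\big(X^{q^{B_{i-1}}}\big)\qquad\text{and}\qquad
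E_{\ell+1}\circ\cdots\circ E_i=X^{q^{m-B_{i-1}}} .
\]
For $i\le\ell$, the first equation identifies the nonleading coefficients
of $E_i$ with $d_{B_i,1},\ldots,d_{B_i,\beta_i}$. By the second equation
and Lemma~\ref{span}, the possible $f_i$ span the subalgebra $R_i'$ of
$R_i$ that these coefficients generate.

Now $R_{i+1}=R_i/(R_i')_+R_i$ and $R_{\ell+1}=\Fq$. By the graded Nakayama
lemma and descending induction, the products $f_i\cdots f_\ell$ span
$R_i$. Taking $i=1$ shows that the stated products generate $T_\beta$ over
$D$. Their number is the number of flags in $W$ with dimensions
$B_1,\ldots,B_\ell$. This is the rank of $T_\beta$ over $D$, so they form
a basis.
\end{proof}

\section{Constructing invariants}\label{sec:construct}

Write $[k]=\{1,\ldots,k\}$. For $I\subset[a]$, let $x_I$ be the tuple
$(x_i)_{i\in I}$ and let $F_I=F_{\Span(x_I)}$. In the next two lemmas,
$\Lambda$ is any polynomial ring over $\Fq$, in variables other than
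$x_1,\ldots,x_a$, and $E$ is any $q$-polynomial over $\Lambda$.

\begin{lemma}\label{onestep}
If $f\in\Lambda[u_1,\ldots,u_s]^{\GL_s(\Fq)}$, then
\[
\sum_{I\subset[a],\ |I|=s}f(x_I)\prod_{j\in[a]\setminus I}
\frac{E(x_j)}{F_I(x_j)}
\quad\text{lies in}\quad\Lambda[x_1,\ldots,x_a].
\]
\end{lemma}

\begin{proof}
Each denominator is a product of pairwise nonproportional $\Fq$-linear
forms. Fix a linear form $l=\sum_{i\in\Sigma}\lambda_ix_i$ with all
$\lambda_i\ne0$. We show that the sum has no pole along $l$.

The form $l$ divides the denominator indexed by $I$ exactly when
$|\Sigma\setminus I|=1$. Group these terms according to $J=I\cup\Sigma$.
The group belonging to $J$ is
\[
Z=\sum_{i\in\Sigma}\theta_i\,\frac{E(x_i)}{F_{J\setminus i}(x_i)},
\qquad\text{where}\quad
\theta_i=f(x_{J\setminus i})\prod_{j\in[a]\setminus J}
\frac{E(x_j)}{F_{J\setminus i}(x_j)} .
\]
We work in the localization at $(l)$, which contains each $\theta_i$.
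Modulo $l$, the tuples $x_{J\setminus i}$ with $i\in\Sigma$ are bases of
one space $\overline U$. So all $\theta_i$ have the same residue $\theta$.
Since $F_{J\setminus i}(l)=\lambda_iF_{J\setminus i}(x_i)$, the residue of
$l/F_{J\setminus i}(x_i)$ is $\lambda_i/\eta$, where $\eta$ is the product
of the nonzero elements of $\overline U$. Hence
\[
lZ\equiv\frac\theta\eta\sum_{i\in\Sigma}\lambda_iE(x_i)
=\frac\theta\eta\,E(l)\equiv0\pmod l. \qedhere
\]
\end{proof}

Fix $\beta\le\alpha$, and let $C_i=[A_i]\setminus[A_{i-1}]$ be the $i$-th
block of indices. A \emph{chain} is a sequence of sets
$I_0=\varnothing,I_1,\ldots,I_\ell$ with $I_i\subset I_{i-1}\cup C_i$ and
$|I_i|=B_i$. It \emph{drops} the indices in
$(I_{i-1}\cup C_i)\setminus I_i$ at stage $i$. Each index in
$[A_i]\setminus I_i$ is dropped exactly once, at a stage no later than $i$.
For $\GL_{B_i}(\Fq)$-invariant polynomials $f_i$ in $B_i$ variables over
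$\Lambda$, set
\begin{equation}\label{Y}
Y_E(f_1,\ldots,f_\ell)=\sum_{\text{chains}}\ \prod_{i=1}^\ell
\bigg(f_i(x_{I_i})\prod_{j\in(I_{i-1}\cup C_i)\setminus I_i}
\frac{E(x_j)}{F_{I_i}(x_j)}\bigg).
\end{equation}

\begin{lemma}\label{polynomial}
The sum $Y_E(f_1,\ldots,f_\ell)$ lies in $\Lambda[x_1,\ldots,x_a]$.
\end{lemma}

\begin{proof}
The case $\ell=1$ is Lemma~\ref{onestep}. For $\ell>1$, we claim that
\begin{equation}\label{recursion}
Y_E(f_1,\ldots,f_\ell)=\sum_{I\subset[a],\ |I|=B_\ell}
f_\ell(x_I)\,Y_{F_I}(f_1,\ldots,f_{\ell-1})
\prod_{j\in[a]\setminus I}\frac{E(x_j)}{F_I(x_j)} .
\end{equation}
Indeed, the numerator of the term of $Y_{F_I}(f_1,\ldots,f_{\ell-1})$
indexed by $I_0,\ldots,I_{\ell-1}$ contains the product of the $F_I(x_j)$
over $j\in[A_{\ell-1}]\setminus I_{\ell-1}$. This product vanishes unless
$I\subset I_{\ell-1}\cup C_\ell$. In that case it cancels against the
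matching denominators in \eqref{recursion}, leaving the term of \eqref{Y}
with $I_\ell=I$.

Let $U$ be spanned by new variables $u_1,\ldots,u_{B_\ell}$. By induction,
applied over the polynomial ring $\Lambda[u]^{\GL(U)}$, the sum
$Y_{F_U}(f_1,\ldots,f_{\ell-1})$ is a polynomial in $u$ and
$x_1,\ldots,x_{A_{\ell-1}}$ that is $\GL(U)$-invariant. Rename these $x_j$
as new variables $x_j'$, multiply by $f_\ell(u)$, and apply
Lemma~\ref{onestep} over $\Lambda[x']$. Setting $x_j'=x_j$ shows that
\eqref{recursion} is a polynomial.
\end{proof}

\begin{definition}\label{generators}
Let $\beta\le\alpha$ with $|\beta|\le m$, let $f\in\cM_\beta$, and let
$c=(c_{a+1},\ldots,c_n)$ with $0\le c_j<q^{m-|\beta|}$. Define
$\widetilde Y_{\beta,f,c}$ by \eqref{Y} with $E=F$ and with
$f_\ell(x_{I_\ell})$ replaced by
\[
f_\ell(x_{I_\ell})\prod_{j>a}F_{I_\ell}(x_j)^{c_j}.
\]
Define $Y_{\beta,f,c}$ in the same way with $E=X^{q^m}$.
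\end{definition}

By Lemma~\ref{polynomial} with $\Lambda=D[x_{a+1},\ldots,x_n]$, the sum
$\widetilde Y_{\beta,f,c}$ lies in $D[x_1,\ldots,x_n]$. Its reduction
modulo $D_+$ is $Y_{\beta,f,c}$, and it is homogeneous of degree
\begin{equation}\label{degree}
\kappa(\beta)+\sum_i\deg f_i+q^{|\beta|}\sum_{j>a}c_j .
\end{equation}

We will use the following observation three times.
\begin{quote}
$(*)$\ Substitute linearly independent elements of $W$ for some of
$x_1,\ldots,x_a$, and leave the other variables alone. Then no denominator
in $\widetilde Y_{\beta,f,c}$ becomes zero. Since $F$ vanishes on $W$,
every chain that drops a substituted index contributes zero.
\end{quote}

\begin{prop}\label{invariant}
The image of $\widetilde Y=\widetilde Y_{\beta,f,c}$ in $\tQ$ is
$G_{\alpha,r}$-invariant.
\end{prop}

\begin{proof}
Scaling one of $x_1,\ldots,x_a$ fixes each term. The group is generated by
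these scalings and the transvections $g:x_j\mapsto x_j+x_i$, where
$i\le a$, $j\neq i$, and either $j>a$ or the block of $j$ does not precede
that of $i$. It suffices to show that $g\widetilde Y-\widetilde Y$ vanishes
on setting $x_i=w$, for each $w\in W$.

This is clear for $w=0$. For $w\ne0$, by $(*)$, only chains that never drop
$i$ contribute. In the term of such a chain, $x_j$ occurs only in factors
belonging to stages $k$ with $i\in I_k$. If $j\in I_k$, then
$x_j\mapsto x_j+w$ is a change of basis in $x_{I_k}$, which alters neither
$f_k(x_{I_k})$ nor $F_{I_k}$. If $j\notin I_k$, then $x_j$ occurs only
through $F(x_j)$ and $F_{I_k}(x_j)$, and both $q$-polynomials vanish at
$w$. So each contributing term is fixed by $x_j\mapsto x_j+w$.
\end{proof}

\section{Hilbert series and bases}\label{sec:hilbert}

Throughout this section, $G=G_{\alpha,r}$. The \emph{type} of $v\in W^n$ is
the tuple $\beta$ with $\dim U_i(v)=B_i$ for all $i$. The types that occur
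are the $\beta\le\alpha$ with $|\beta|\le m$. Order them
lexicographically by $\prec$, and define graded ideals of $\tQ^G$ by
\begin{align*}
\cF_\beta&=\{h\in\tQ^G: h(v)=0\text{ for all $v$ of type}\succ\beta\},\\
\cF_{\prec\beta}&=\{h\in\tQ^G: h(v)=0\text{ for all $v$ of type}\succeq\beta\}.
\end{align*}
These form a finite filtration from $0$ to $\tQ^G$.

Fix a type $\beta$, and use the flag $U_i$ of Section~\ref{sec:dickson}.
Let $J\subset[a]$ consist of the first $\beta_i$ indices of each block
$C_i$. For $h\in\tQ$, define $\rho_\beta(h)\in T[x_{a+1},\ldots,x_n]$ by
making the substitutions $x_J=(w_1,\ldots,w_{|\beta|})$ and $x_j=0$ for
$j\in[a]\setminus J$ in the reduced representative of $h$. Set
\[
\epsilon_\beta=\prod_{i=1}^\ell\ \prod_{w\in W\setminus U_i}
w^{\alpha_i-\beta_i},\qquad y_j=F_{U_\ell}(x_j)\quad(j>a),
\]
and let $M_\beta$ be the free $T_\beta$-module on the monomials $y^c$ with
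$0\le c_j<q^{m-|\beta|}$.

\begin{lemma}\label{upper}
The map $\rho_\beta$ embeds $\cF_\beta/\cF_{\prec\beta}$ in
$\epsilon_\beta M_\beta$.
\end{lemma}

\begin{proof}
Let $h\in\cF_\beta$ be reduced. Its coefficients lie in $D$, so
$h(\sigma v)=\sigma(h(v))$ for $\sigma\in\GL(W)$. By \eqref{orbits}, the
groups $\GL(W)$ and $G$ together move any point of type $\beta$ to one
whose first $a$ coordinates are those used to define $\rho_\beta$. Hence
$\rho_\beta(h)=0$ exactly when $h\in\cF_{\prec\beta}$.

Substitute only $x_J=(w_1,\ldots,w_{|\beta|})$ in $h$, and call the result
$h'$. Let $j\in C_i\setminus J$ and $w\in W\setminus U_i$. A point $v$ with
these $J$-coordinates and with $v_j=w$ has $\dim U_k(v)\ge B_k$ for all
$k$, with strict inequality for $k=i$. Its type therefore exceeds $\beta$,
and $h(v)=0$. As $h'$ is reduced, it vanishes identically at $x_j=w$. So
$h'$ is divisible by the product of all these distinct linear forms
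$x_j-w$. Setting the $x_j$ with $j\in[a]\setminus J$ to zero gives
$\rho_\beta(h)=\epsilon_\beta h''$ for a reduced polynomial
$h''\in T[x_{a+1},\ldots,x_n]$.

By \eqref{orbits}, $h''$ is unchanged when any $x_j$ is translated by an
element of $U_\ell$. This holds on $W^r$, and hence identically because
$h''$ is reduced. Repeated division by the $y_j$ then gives
$h''=\sum_ct_cy^c$ with $t_c\in T$ and $c_j<q^{m-|\beta|}$.

Finally, suppose $\sigma\in\GL(W)$ stabilizes the flag. Applying $\sigma$
to the coefficients of $\rho_\beta(h)$ amounts to applying it to the $a$
substituted values. By \eqref{orbits}, this does not change
$\rho_\beta(h)$. Since $\sigma$ also fixes $\epsilon_\beta$ and each
$y_j$, it fixes each $t_c$. So $t_c\in T_\beta$.
\end{proof}

\begin{lemma}\label{lower}
The element $\widetilde Y_{\beta,f,c}$ lies in $\cF_\beta$, and
\[
\rho_\beta\big(\widetilde Y_{\beta,f,c}\big)
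=\epsilon_\beta\,y^c\prod_{i=1}^\ell f_i(w_1,\ldots,w_{B_i}).
\]
\end{lemma}

\begin{proof}
The element is invariant by Proposition~\ref{invariant}. If $v$ has type
$\succ\beta$, then $\dim U_i(v)>B_i$ for some $i$. Choose $B_i+1$ linearly
independent coordinates among $v_1,\ldots,v_{A_i}$. Every chain drops one
of their indices, so $\widetilde Y_{\beta,f,c}(v)=0$ by $(*)$.

When we substitute $x_J=(w_1,\ldots,w_{|\beta|})$, only the chain
$I_i=J\cap[A_i]$ survives, again by $(*)$. Its term is
\[
y^c\prod_{i=1}^\ell\bigg(f_i(w_1,\ldots,w_{B_i})
\prod_{j\in C_i\setminus J}\ \prod_{w\in W\setminus U_i}(x_j+w)\bigg).
\]
Setting the $x_j$ with $j\in[a]\setminus J$ to zero gives the stated
polynomial, which is already reduced.
\end{proof}

\begin{theorem}\label{basis}
The $\widetilde Y_{\beta,f,c}$ of Definition~\ref{generators} form a
$D$-basis of $\tQ^{G_{\alpha,r}}$, and the $Y_{\beta,f,c}$ form an
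$\Fq$-basis of $Q^{G_{\alpha,r}}$.
\end{theorem}

\begin{proof}
Fix $\beta$. By Lemma~\ref{lower} and Proposition~\ref{flagbasis}, the map
$\rho_\beta$ carries the $\widetilde Y_{\beta,f,c}$ to a $D$-basis of
$\epsilon_\beta M_\beta$. By Lemma~\ref{upper}, they form a $D$-basis of
$\cF_\beta/\cF_{\prec\beta}\cong\epsilon_\beta M_\beta$. This proves the
first claim. The second follows from Proposition~\ref{count} and
Lemma~\ref{lift}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Sum $t^{\deg Y_{\beta,f,c}}$ using \eqref{degree}. For fixed $\beta$, the
sum over $f$ gives the $(q,t)$-multinomial by
Proposition~\ref{flagbasis}. The sum over each $c_j$ gives
$(1-t^{q^m})/(1-t^{q^{|\beta|}})$.
\end{proof}

\begin{example}
For $G=\GL_4(\FF_2)$ and $m=3$, the basis elements with $\beta=(2)$ are
\[
\sum_{1\le i<j\le4}f(x_i,x_j)\prod_{k\ne i,j}
\frac{x_k^7}{(x_k+x_i)(x_k+x_j)(x_k+x_i+x_j)} .
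\]
Here $f$ is one of $1,d_1,d_1^2,d_2,d_1d_2,d_2^2,d_1d_2^2$, where
$d_1=u_1^2+u_1u_2+u_2^2$ and $d_2=u_1u_2(u_1+u_2)$. Their degrees are
$8,10,12,11,13,14,16$.
\end{example}

\subsection*{Comparison with delta operators}
For $r=0$, Ha, Hai, and Nghia conjectured that the elements
\begin{equation}\label{nested}
\delta_{B_1+1}^{\alpha_1-\beta_1}\Big(f_1\,
\delta_{B_2+1}^{\alpha_2-\beta_2}\big(f_2\cdots
\delta_{B_\ell+1}^{\alpha_\ell-\beta_\ell}(f_\ell)\big)\Big)
\end{equation}
form a basis of $Q^{P_\alpha}$ \cite[Conjectures~1.3 and~1.4]{HHN2}. Their
$f_i$ are Dickson monomials grouped by the partitions $\lambda$ in a
rectangle. Up to sign, these are the tuples in $\cM_\beta$: separating the
partitions with $\lambda_s=0$ from those with $\lambda_s>0$ gives the
recursion in Definition~\ref{Delta}. Their operator $\delta_{s+1}$ is a
quotient of Moore-type determinants. Expanding along the last row gives
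\[
\delta_{s+1}(g)=\sum_{i=1}^{s+1}g(x_1,\ldots,\widehat{x_i},\ldots)\,
\frac{x_i^{q^m}}{F_{[s+1]\setminus i}(x_i)} .
\]

\begin{cor}
The elements \eqref{nested} are polynomials, and they form a basis of
$Q^{P_\alpha}$.
\end{cor}

\begin{proof}
The same expansion gives
$\sum_{i=1}^{s+1}E(x_i)/F_{[s+1]\setminus i}(x_i)=1$ for any monic
$q$-polynomial $E$ of degree $q^s$. We claim that
\[
\delta_{s+1}^h(g)=\sum_{I\subset[s+h],\ |I|=s}g(x_I,x_{s+h+1},\ldots)
\prod_{j\in[s+h]\setminus I}\frac{x_j^{q^m}}{F_I(x_j)} .
\]
Indeed, applying $\delta_{s+1}$ to the formula for $h-1$ produces the term
indexed by $I$ multiplied by
$\sum_{i\in[s+1]\setminus I}F_I(x_i)/F_{[s+1]\setminus i}(x_i)$. This sum
is $1$ by the identity with $E=F_I$. Substituting the claim in
\eqref{nested} gives \eqref{Y} with $E=X^{q^m}$, so Theorem~\ref{basis}
applies.
\end{proof}

\section{Module structure and cofixed spaces}\label{sec:modules}

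Now let $r=0$ and $G=P_\alpha$. Write $\overline\cF_\beta$ and
$\overline\cF_{\prec\beta}$ for the images of $\cF_\beta$ and
$\cF_{\prec\beta}$ in $Q^G$. By the proof of Theorem~\ref{basis}, they are
spanned by the basis elements of type $\preceq\beta$ and $\prec\beta$,
respectively. Set
\[
\overline T_\beta=T_\beta/D_+T_\beta\qquad\text{and}\qquad
S_\beta=\Fq[w_1,\ldots,w_{|\beta|}]^{P_\beta}\subset T_\beta .
\]
The substitution defining $\rho_\beta$ maps $S^G$ to $S_\beta$, and so
makes both rings into $S^G$-modules. We write $M[-i]$ for $M$ with its
degrees raised by $i$.

\begin{prop}\label{filtration}
Each $\overline\cF_\beta$ is an ideal of $Q^G$ that is stable under the
Steenrod reduced powers, and
$\overline\cF_\beta/\overline\cF_{\prec\beta}\cong
\overline T_\beta[-\kappa(\beta)]$ as $S^G$-modules. For $G=\GL_n(\Fq)$,
the Dickson invariants $d_{n,i}(x_1,\ldots,x_n)$ with $i>k$ annihilate
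$\overline\cF_{(k)}$.
\end{prop}

\begin{proof}
The ring $\tQ^G$ maps onto $Q^G$, so the image of an ideal is an ideal.
The filtration of $\tQ^G$ splits over $D$. The isomorphism is therefore
the reduction of $\cF_\beta/\cF_{\prec\beta}\cong\epsilon_\beta T_\beta$.

The reduced powers are the homogeneous components of the algebra
endomorphism of $T[x_1,\ldots,x_n]$ that sends each linear form $l$ to
$l+l^q$. This map commutes with $\GL(W)$, with $G$, and with evaluation at
each point of $W^n$. It thus acts on $\tQ$ and preserves both $\cF_\beta$
and $D_+\tQ$.

If the coordinates of $v\in W^n$ span a space $U$ of dimension $s$, then
\begin{equation}\label{restrict}
X^{q^n}+\sum_{i=1}^nd_{n,i}(v)X^{q^{n-i}}=F_U(X)^{q^{n-s}} .
\end{equation}
So for $i>k$, the function $d_{n,i}$ vanishes at all points of type at most
$(k)$, and it annihilates $\cF_{(k)}$.
\end{proof}

For $G=\GL_n(\Fq)$, this proves \cite[Conjecture~1.11]{HHN2}. The last
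statement of the next result is the parabolic form of
\cite[Conjecture~1.3]{LRS}.

\begin{theorem}\label{cofixed}
The cofixed space $S_{P_\alpha}$ has a filtration by graded
$S^{P_\alpha}$-submodules with one quotient $S_\beta[-\tau(\beta)]$ for
each $\beta\le\alpha$, where $\tau(\beta)=\sum_i\alpha_i(q^{B_i}-1)$. In
particular,
\[
\Hilb(S_{P_\alpha},t)=\sum_{\beta\le\alpha}t^{\tau(\beta)}
\prod_{i=1}^\ell\prod_{j=0}^{\beta_i-1}
\frac1{1-t^{q^{B_i}-q^{B_{i-1}+j}}} .
\]
\end{theorem}

\begin{proof}
Let $m\ge n$. Multiplication into the top degree $n(q^m-1)$ is a
$G$-invariant perfect pairing on $Q$ \cite[Section~3]{LRS}. It identifies
the $S^G$-module $Q_G$ with the dual of $Q^G$. The ring $\overline T_\beta$
is an Artinian complete intersection, so it is self-dual. By
\eqref{multinomial}, its top degree is $\sum_i\beta_i(q^m-q^{B_i})$.
Dualizing Proposition~\ref{filtration} gives a filtration of $Q_G$ with
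quotients $\overline T_\beta[-\tau(\beta)]$, in an order independent of
$m$.

The map $S_\beta\to\overline T_\beta$ is onto by
Proposition~\ref{flagbasis}. Comparing Hilbert series shows that it is
bijective in degrees below $q^m-q^n$. The map $S_G\to Q_G$ is also
bijective in these degrees. Letting $m$ grow, we see that for each $d$ the
module $S_G/(S_G)_{>d}$ has a filtration whose quotients are the
corresponding truncations of the $S_\beta[-\tau(\beta)]$.

For each $d$, such filtrations, together with the isomorphisms on their
quotients, form a finite nonempty set. These sets form an inverse system
under truncation. Its limit is nonempty, and any element of the limit is
the required filtration.
\end{proof}

\begin{remark}
For $G=\GL_n(\Fq)$, equation \eqref{restrict} shows that $d_{n,i}$ acts on
$S_{(k)}=\Fq[d_{k,1},\ldots,d_{k,k}]$ as $d_{k,i}^{\,q^{n-k}}$ for $i\le k$
and as zero for $i>k$. The $k$-th quotient is therefore free of rank
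$q^{k(n-k)}$ over $\Fq[d_{n,1},\ldots,d_{n,k}]$. Lifting bases gives a
Stanley decomposition of $S_G$ over the Dickson algebra; compare the
question on such decompositions raised in~\cite{LRS}.
\end{remark}

\section{Orbits and reflection groups}\label{sec:orbits}

By Proposition~\ref{count}, the dimension of $Q^{G_{\alpha,r}}$ is the
number of orbits of $G_{\alpha,r}$ on $(\FF_{q^m})^n$. Drescher and Shepler
suggest in \cite[Section~9]{DS} that such a count may hold for every
reflection group. It does not, and in the local case we can say exactly
when it holds.

\begin{cor}\label{criterion}
In the setting of Theorem~\ref{hyperplane}, $\dim Q^G=\orb_m(G)$ if and
only if $\nu_i\le pe$ for all $i$.
\end{cor}

\begin{proof}
Let $N=q^m$. The group fixes the $N^{n-1}$ points with $z=0$ and acts
freely on the rest, so
\[
\orb_m(G)=N^{n-1}+\frac{N-1}{e}\cdot\frac{N^{n-1}}{|K|}.
\]
At $t=1$, the term $j=N-1$ in Theorem~\ref{hyperplane} contributes
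$N^{n-1}$. Each of the other $(N-1)/e$ terms contributes at least
$N^{n-1}/|K|$, with equality exactly when $\lceil N-j\rceil_p\ge\nu_i$ for
all $i$. The least value of $N-j$ among these terms is $e+1$, and
$\lceil e+1\rceil_p\ge\nu_i$ is equivalent to $\nu_i\le pe$.
\end{proof}

\begin{example}
The upper unitriangular group in $\GL_2(\FF_4)$ has $e=1$ and $\nu_1=4$.
For $m=1$, it has $7$ orbits, whereas $\dim Q^G=8$.
\end{example}

The condition in Corollary~\ref{criterion} always holds when $q$ is prime.
Even then, the count can fail for groups with several reflecting
hyperplanes.

\begin{example}
Let $q=p\ge5$ and $m=1$. The orthogonal group $G$ of $\psi=x_1x_2+x_3^2$ is
generated by reflections, and by Witt's theorem it has $p+1$ orbits on
$\FF_p^3$. The invariants $1,\psi,\ldots,\psi^{p-1}$ are nonzero in $Q$ and
have degrees at most $2p-2$. The top degree $3p-3$ contains another
invariant. So does degree $3p-5$, since that component is dual to the
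self-dual module of quadratic forms, which contains $\psi$. As
$3p-5>2p-2$, we obtain $\dim Q^G\ge p+2$.
\end{example}

We do not know a characterization of all groups $G$ with
$\dim Q^G=\orb_m(G)$.

\end{document}
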